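\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{Thm}[subsection]{Theorem}
\newtheorem{Lem}[subsection]{Lemma}
\newtheorem{Prop}[subsection]{Proposition}
\theoremstyle{remark}
\newtheorem{Rem}[subsection]{Remark}
\numberwithin{equation}{section}

\newcommand\RR{\mathbb{R}}
\newcommand\CC{\mathbb{C}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\calA{\mathcal{A}}
\newcommand\calC{\mathcal{C}}
\newcommand\calF{\mathcal{F}}
\newcommand\sw{\mathcal{S}'\Omega}
\newcommand\bff{\mathbf{f}}
\newcommand\bfg{\mathbf{g}}
\newcommand\bfh{\mathbf{h}}
\newcommand\eps{\varepsilon}
\newcommand\Rae{\RR_{\mathrm{an},\exp}}
\newcommand\cut{\mathbin{\llcorner}}
\newcommand\dist{\operatorname{dist}}
\newcommand\tr{\operatorname{tr}}
\newcommand\supp{\operatorname{supp}}

\begin{document}

\title[Uniform Stokes decompositions]{Tempered currents and uniform Stokes decompositions for families of flat connections}
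\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\nabla_s$ be a subanalytic family of flat connections, of any rank, on open subsets of $\RR^n$. We prove that for every $s$ the domain can be cut into boundedly many cells, on each of which the flat sections have the same norms, up to a polynomial factor, as those of a direct sum $\bigoplus(d-d\varphi_i)$. The cells and the exponents $\varphi_i$ have bounded complexity in $\Rae$, and the polynomial factor is uniform in $s$. Nothing is assumed about the way in which the family degenerates. For a single meromorphic connection such a decomposition follows from the resolution of turning points by Kedlaya and Mochizuki, which our proof does not use. We deduce that the cohomology of tempered currents twisted by $\nabla_s$ is dual to rapid decay homology and has bounded dimension. We also deduce that, on a compact manifold, the Laplacian of $\nabla_s$ has boundedly many eigenvalues below a fixed negative power of the size of the connection.
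\end{abstract}
\maketitle

\section{Introduction}

\subsection{The Kedlaya--Mochizuki theorem}
Let $p$ be a real polynomial on $\RR^n$. A.~Braverman and M.~Braverman \cite{BB} conjectured that the tempered currents with the differential $d-dp$ compute, with a shift by one, the reduced cohomology of $p^{-1}(t)$ for $t\gg0$. They proved this for homogeneous $p$. Their complex belongs to the connection of rank one whose flat section is $e^p$. To treat a connection of higher rank, one must first know how large its flat sections are.

For a single meromorphic connection the answer comes from the resolution of turning points, conjectured by C.~Sabbah and proved in \cite{Ked,Moc}. Together with the asymptotic existence theorem (cf.\ \cite{Sab}), it gives the following.

\begin{Thm}[\textbf{Kedlaya, Mochizuki}]\label{T:KM}
Let $\nabla$ be a flat meromorphic connection on a complex manifold, with poles along a divisor $D$. Near each point, the complement of $D$ is a finite union of subanalytic sets with the following property. On each of them a gauge transformation, which has polynomial growth together with its inverse, takes $\nabla$ to a direct sum of connections $d-d\varphi_i$ with subanalytic $\varphi_i$.
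\end{Thm}

This theory underlies Hien's duality theorem \cite{Hien}, Morando's finiteness theorem for tempered solutions \cite{Mor}, and the Riemann--Hilbert correspondence of D'Agnolo and Kashiwara \cite{DK}.

Theorem \ref{T:KM} gives no uniform information on a degenerating family, such as $\nabla_0+t\phi$ with $t\to\infty$, because there is no connection in the direction of the parameter. For one variable and one parameter, Iwano and Sibuya \cite{IS} divided a neighborhood of a turning point into finitely many regions in which the equation can be reduced. Katzarkov, Noll, Pandit and Simpson \cite{KNPS} attached to $\nabla_0+t\phi$, on a Riemann surface, a limit map to a Euclidean building. For a reduced spectral curve they showed that, away from the branch points, this map locally takes values in an apartment. Kuwagaki \cite{Kuw} proved a Riemann--Hilbert correspondence with a parameter in all dimensions. It takes summability as an axiom, and he verified this axiom under a semisimplicity hypothesis.

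\subsection{The main result}\label{SS:main}
In this paper we prove a version of Theorem \ref{T:KM} with parameters, with no restriction on the rank, the dimension or the degeneration.

\emph{Subanalytic} will mean globally subanalytic, and \emph{definable} will mean definable in the o-minimal structure $\Rae$ \cite{DM}. A collection of sets or functions has \emph{bounded complexity} if all its members belong to finitely many fixed definable families.

Suppose that for each $s$ in a subanalytic set $S$ we are given an open set $X_s\subset\RR^n$, a subbundle $E_s\subset X_s\times\CC^q$ of rank $r$, and a continuous 1-form $A_s$ on $X_s$ with values in $q\times q$ matrices. We assume that these data are subanalytic in $(s,x)$, and that $E_s$ is locally spanned by solutions of $dy=A_sy$. Thus $\nabla_s=d-A_s$ is a flat connection on $E_s$. We denote its local system of flat sections by $L_s$.

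Fix a \emph{weight}. By this we mean a subanalytic function
$$
\rho=\rho(s,x)\ \ge\ \rho_0:=\max\big(2,\,|x|,\,|A_s(x)|\big)
$$
such that $1/\rho$, extended by zero outside $X_s$, is 1-Lipschitz in $x$. For example, $1/\rho$ can be the largest 1-Lipschitz function that vanishes outside $X_s$ and is at most $1/\rho_0$ on $X_s$. If $X_s=\RR^n$ and $A_s$ is a polynomial of degree at most $l\ge1$ with coefficients bounded by $h(s)\ge1$, one can take $\rho=Ch(s)(1+|x|)^l$.

\begin{Thm}\label{T:main}
There are $m$ and $N$ such that, for every $s\in S$, the set $X_s$ has a partition into at most $m$ definable cells with the following property. On each cell $Z$ there are a flat frame $f_1,\dots,f_r$ of $E_s$ and definable functions $\varphi_1,\dots,\varphi_r:Z\to\RR$ such that
\begin{equation}\label{E:main}
\rho^{-N}\max_i|c_i|e^{\varphi_i}\ \le\ \Big|\sum_i c_if_i\Big|\ \le\ \rho^{N}\max_i|c_i|e^{\varphi_i}
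\end{equation}
on $Z$, for all $c\in\CC^r$. The cells and the functions $\varphi_i$, for all $s$ together, have bounded complexity.
\end{Thm}

\begin{Rem}
{\it a)} The Hermitian norms for which a given basis is orthogonal form a flat in the symmetric space $GL_r(\CC)/U_r$. So the theorem keeps the metric of $E_s$ within $O(\log\rho)$ of boundedly many flats. In \cite{KNPS} distances are divided by $t$, and this error disappears in the limit. Hence the limit map of \cite{KNPS} sends every compact set into finitely many apartments. This includes neighborhoods of the branch points, and the spectral curve need not be reduced.

{\it b)} The theorem describes norms. It gives neither asymptotic expansions nor meromorphic exponents, so it does not replace the formal results of \cite{Ked,Moc}.
\end{Rem}

\subsection{Tempered cohomology and small eigenvalues}
Suppose now that each $A_s$ is smooth. Let $\sw^\bullet(X_s;E_s)$ be the complex of $E_s$-valued currents $\omega$ such that, for some $C$ and $N$,
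$$
|\langle\omega,\phi\rangle|\le C\sup\ \rho^N\sum_{|\alpha|\le N}|\partial^\alpha\phi|
\qquad\text{for all test forms }\phi .
$$
Its differential is $\nabla_s$. For $X_s=\RR^n$ these are the usual tempered currents.

Let $\calC^N_\bullet$ be the complex of definable chains in $X_s$, not necessarily compact, whose coefficients lie in the dual local system $L_s^*$ and decay faster than $\rho^{-N}$ (cf.\ Section \ref{SS:chains}). Put
$$
H^{\rm rd}_k(X_s;L_s^*)=\varprojlim_N H_k(\calC^N_\bullet).
$$
This is a real version of the rapid decay homology of \cite{BE,Hien}.

\begin{Thm}\label{T:coh}
For every $s$ and $k$ there is an isomorphism
$$
H^k\big(\sw^\bullet(X_s;E_s),\nabla_s\big)\ \simeq\ H^{\rm rd}_k(X_s;L_s^*)^* .
$$
The dimension of these spaces is bounded independently of $s$.
\end{Thm}

For a single meromorphic connection, finiteness and a topological description of tempered cohomology belong to the theory of \cite{Mor,DK}. What is new in Theorem \ref{T:coh} is the uniform bound, together with a proof that needs no resolution of turning points. For bounds on algebraic de Rham cohomology, see \cite{HT}. In Section \ref{SS:fiber} we check that for $d-dp$ the theorem gives the answer predicted in \cite{BB}.

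Next let $M\subset\RR^n$ be a compact real analytic submanifold with a Riemannian metric, and let $E\subset M\times\CC^q$ be a real analytic subbundle. Let $\nabla_s=d-A_s$ be a subanalytic family of smooth flat connections on $E$. Put $h(s)=2+\sup|A_s|$, and let $\Delta_s=\nabla_s\nabla_s^*+\nabla_s^*\nabla_s$ act on $E$-valued forms.

\begin{Thm}\label{T:spec}
There are $m$ and $N$ such that, for every $s$, the operator $\Delta_s$ has at most $m$ eigenvalues in $[0,h(s)^{-N}]$, counted with multiplicity.
\end{Thm}

For the Witten deformation $d-t\,df$ by a subanalytic function, the exponentially small eigenvalues were described by Le Peutrec, Nier and Viterbo \cite{LNV}. In Theorem \ref{T:spec} the rank and the monodromy are arbitrary, and the threshold is polynomial.

\subsection{Sketch of the proof}
{\it Step 1.} Along a curve, the equation $dy=Ay$ can be diagonalized piecewise, up to an error whose integral is $O(\log\rho)$. This is uniform in subanalytic families of curves. On each piece the norm on flat sections moves in a flat, in the direction of a fixed Weyl chamber. The flat may depend on the curve in a way that we do not control.

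{\it Step 2.} A cell of dimension $d$ is swept out by such arcs, whose ends trace two cells of dimension $d-1$. By induction, the norms at the ends lie near boundedly many flats. Gaussian elimination then gives boundedly many flats such that both ends of every arc lie near one of them.

{\it Step 3.} A path that moves in the direction of a Weyl chamber stays near \emph{every} flat that passes near its two ends. So the flats of Step 2 serve for the whole cell. The exponents are parametric integrals of subanalytic functions, hence definable. This proves Theorem \ref{T:main}.

{\it Step 4.} On each cell we push chains in the direction in which their coefficients decrease. By Mayer--Vietoris, the identity map of rapidly decaying chains is then homotopic, with polynomial bounds, to a map of bounded rank. A \v Cech argument carries this over to currents and to $L^2$ forms.

\subsection{Examples}
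{\it a)} The cells that we construct depend on $s$ through boundedly many extra constants, which come from the transition matrices between flat frames. Such matrices are not tame in $s$. Let
$$
\sigma=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad \tau=\begin{pmatrix}0&-1\\1&0\end{pmatrix},
$$
and let $b$ be a continuous piecewise linear function supported in $[0,1]$, with integral $1$. For $A_s=s\big(b(x)\sigma+b(x-1)\tau+b(x-2)\sigma\big)dx$, the transport from $0$ to $3$ is $e^{s\sigma}e^{s\tau}e^{s\sigma}$. Its norm is $e^{2|s|}$ for $s\in\pi\ZZ$, and $1$ for $s\in\frac\pi2+\pi\ZZ$.

{\it b)} The threshold in Theorem \ref{T:spec} cannot be a constant. On the circle take $A_s=\left(\begin{smallmatrix}0&s\\0&0\end{smallmatrix}\right)d\theta$ with $s>1$. On the $k$-th Fourier mode, $\nabla_s$ has determinant $-k^2$ and norm at least $s$. So it has a singular value at most $k^2/s$, and $\Delta_s$ has at least $\sqrt s$ eigenvalues in $[0,1]$.

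\section{Norms of flat sections}

\subsection{Conventions}
We use cell decomposition, triangulation, Hardt triviality, definable choice, Tietze extension and partitions of unity for o-minimal structures \cite{Dries}. All of these can be carried out in families, so they preserve bounded complexity. We also use the theorem of Comte, Lion and Rolin \cite{CLR}: \emph{if $f(u,t)$ is subanalytic and integrable in $t$ for each $u$, then $\int f(u,t)\,dt$ is a definable function of $u$.}

``Bounded'' always means bounded independently of $s$ and of all auxiliary parameters. We write $f\lesssim g$ if $f\le\rho^Ng$ with bounded $N$, and $f\approx g$ if $f\lesssim g\lesssim f$. Since $\rho\ge2$, constant factors are absorbed in this notation. The sets $\{x\in X_s:\rho\le R\}$ are compact.

For a basis $\bff=(f_1,\dots,f_r)$ of a vector space and $\alpha\in\RR^r$, put
$$
\Big\|\sum c_if_i\Big\|_{\bff,\alpha}=\max_i|c_i|e^{\alpha_i}.
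$$
We call $\alpha$ \emph{dominant} if $\alpha_1\ge\dots\ge\alpha_r$.

\subsection{Flat sections along a curve}
Call a continuous subanalytic curve $\gamma:J\to X_s$ \emph{normal} if the interval $J$ contains its left endpoint, $|\gamma'|\le\sqrt n$, the function $\rho(\gamma(t))$ is nondecreasing, and $|t|\le\rho(\gamma(t))$.

The arcs of a subanalytic family can be cut into boundedly many pieces with normal parametrizations. Indeed, cut so that on each piece $\rho$ is monotone and one coordinate $x_j$ has the largest derivative in absolute value. Then use $x_j$ or $-x_j$ as the parameter. The left endpoint can be added because the sets $\{\rho\le R\}$ are compact. We add the right endpoint whenever it lies in $X_s$.

\begin{Prop}\label{P:curve}
Let $\gamma_u:J_u\to X_{s(u)}$ be a subanalytic family of normal curves. Then $J_u$ can be cut at boundedly many points, depending subanalytically on $u$, so that the following holds on each resulting interval $I$ (taken closed in $J_u$). There are locally bounded functions $\lambda_1\ge\dots\ge\lambda_r$, subanalytic in $(u,t)$, and a basis $\bff$ of flat sections along $I$, such that for every flat section $y$
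$$
|y(t)|\approx\|y\|_{\bff,p(t)},\qquad p_i(t)=\int_a^t\lambda_i,\qquad t\in I .
$$
Here $a$ is the left endpoint of $I$, and $\rho$ is evaluated at $\gamma_u(t)$.
\end{Prop}

The proof is in the Appendix. The next two lemmas are quantitative forms of familiar properties of apartments in a Euclidean building. The building version of Lemma \ref{L:between} is used in \cite{KNPS}, and it is related to the Morse lemma of \cite{KLP}.

\begin{Lem}\label{L:two}
Let $\bff$ and $\bfg$ be bases of a space $V$ of dimension $r$. Then $\RR^r\times\RR^r$ is a union of at most $(r!)^2$ sets, each given by at most $r^3$ affine inequalities, with the following property. For each of these sets there are a basis $\bfh$, a permutation $\pi$ and a vector $b\in\RR^r$ such that, for all $(\alpha,\beta)$ in the set, the ratios
$$
\|\cdot\|_{\bff,\alpha}\big/\|\cdot\|_{\bfh,\alpha},\qquad
\|\cdot\|_{\bfg,\beta}\big/\|\cdot\|_{\bfh,\pi\beta+b}
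$$
lie between two positive constants that depend only on $r$.
\end{Lem}

\begin{proof}
Let $T$ be the matrix that takes $\bff$-coordinates to $\bfg$-coordinates. Choose $(i,j)$ maximizing $e^{\beta_i}|T_{ij}|e^{-\alpha_j}$. Use this entry as a pivot to clear its row and its column, and repeat with the remaining rows and columns.

We obtain $T=T_1PT_2$, where $P$ is a monomial matrix. The three factors depend only on $T$ and on the sequence of pivot positions. There are at most $(r!)^2$ such sequences, and the set of $(\alpha,\beta)$ for which a given sequence can be chosen is defined by affine inequalities.

Write $e^\alpha$ and $e^\beta$ for the corresponding diagonal matrices. By the choice of the pivots, $e^\beta T_1e^{-\beta}$ and $e^\alpha T_2e^{-\alpha}$ are products of at most $r^2$ elementary matrices with multipliers of modulus at most $1$. So they and their inverses are bounded in terms of $r$. Let $\bfh$ be the basis in which the vector with $\bff$-coordinates $c$ has coordinates $T_2c$. The permutation $\pi$ and the vector $b$ are read off from $P$.
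\end{proof}

\begin{Lem}\label{L:between}
Let $\bff,\bfh$ be bases of $V$, and let $p$, $q$ and $\beta-\alpha$ be dominant. Suppose that
$$
\|\cdot\|_{\bff,0}\approx\|\cdot\|_{\bfh,\alpha},\qquad \|\cdot\|_{\bff,p+q}\approx\|\cdot\|_{\bfh,\beta}.
$$
Then $\|\cdot\|_{\bff,p}\approx\|\cdot\|_{\bfh,\alpha+p}$.
\end{Lem}

\begin{proof}
After rescaling $\bfh$ we may assume that $\alpha=0$. Put $\delta=p+q$. The spans of $f_1,\dots,f_k$ and of $h_k,\dots,h_r$ have a nonzero vector in common. Evaluating the four norms on it gives $e^{\delta_k}\lesssim e^{\beta_k}$. By symmetry $e^{\delta_k}\approx e^{\beta_k}$, so we may assume that $\beta=\delta$.

Write $h_k=\sum_iT_{ik}f_i$. The two hypotheses give
$$
|T_{ik}|\lesssim\min\big(1,e^{\delta_k-\delta_i}\big)\le e^{p_k-p_i}.
$$
The last inequality holds for $i\ge k$ because $p$ is dominant, and for $i<k$ because $q$ is dominant. Hence $\|h_k\|_{\bff,p}\lesssim e^{p_k}$ for all $k$, and so $\|\cdot\|_{\bff,p}\lesssim\|\cdot\|_{\bfh,p}$. Exchanging $\bff$ and $\bfh$ gives the opposite inequality.
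\end{proof}

\section{Proof of Theorem \ref{T:main}}

\subsection{The induction}
We prove the following statement by induction on $d$. \emph{For every subanalytic family of sets $Z_u\subset X_{s(u)}$ of dimension at most $d$, the conclusion of Theorem \ref{T:main} holds with $Z_u$ in place of $X_s$, uniformly in $u$.} A flat frame over a subset means a frame of the restriction of $L_s$ to that subset. We may always cut the family into finitely many subanalytic parts and treat them separately. We omit $u$ and $s$ from the notation.

The case $d=0$ is trivial. The case $d=1$ is Proposition \ref{P:curve}, since the functions $p_i$ are definable by \cite{CLR}. Let $d\ge2$.

\subsection{Sweeping by arcs}
Embed $X$ in $\RR^{n+1}$ by $x\mapsto(\rho(x),x)$. By cell decomposition and the induction hypothesis, we may assume that $Z$ is a cell of dimension $d$. Forget the last free coordinate of this cell and all later coordinates. This maps $Z$ onto a cell $Z'$ of dimension $d-1$, and the fibers are arcs. Since $d\ge2$, the coordinate $\rho$ is not forgotten. Hence $\rho$ is constant on each arc, and both ends of each arc lie in $X$.

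Cut the arcs into normal pieces and apply Proposition \ref{P:curve}, with $z\in Z'$ among the parameters. Decompose $Z$ again along the cut points, and dispose of the sets of smaller dimension by induction. We may then assume that the proposition holds on each closed arc with no further cuts.

Reparametrize the closed arcs by $[0,1]$, keeping their normal orientation. We get a subanalytic map
$$
\Gamma:Z'\times[0,1]\to X
$$
that is continuous in the second variable. After one more subdivision of $Z'$, it is continuous \cite[Ch.~6, \S2]{Dries} and maps $Z'\times(0,1)$ homeomorphically onto $Z$.

Since $Z'\times[0,1]$ is contractible, $\Gamma^*L$ is constant. Let $V$ be its space of sections, and let $|\cdot|_{z,t}$ be the norm on $V$ at the point $\Gamma(z,t)$. By Proposition \ref{P:curve}, for each $z$ there is a basis $\bff(z)$ of $V$ with
\begin{equation}\label{E:arc}
|\cdot|_{z,t}\approx\|\cdot\|_{\bff(z),\,p(z,t)} .
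\end{equation}
Here $p(z,0)=0$, and both $p(z,t)$ and $p(z,1)-p(z,t)$ are dominant. The function $p$ is definable, jointly in $(u,z,t)$, by \cite{CLR}. We know nothing about the dependence of $\bff(z)$ on $z$.

\subsection{The ends of the arcs}
The maps $\Gamma(\cdot,0)$ and $\Gamma(\cdot,1)$ retain the coordinates of $Z'$. So they are homeomorphisms of $Z'$ onto subanalytic sets of dimension $d-1$, to which the induction hypothesis applies. Cells are connected, so the resulting flat frames come from bases of $V$.

We obtain a partition of $Z'$ into boundedly many definable sets. On each of them there are two \emph{constant} bases $\bfg^0,\bfg^1$ of $V$ and definable functions $\alpha^0,\alpha^1$ with
$$
|\cdot|_{z,0}\approx\|\cdot\|_{\bfg^0,\alpha^0(z)},\qquad
|\cdot|_{z,1}\approx\|\cdot\|_{\bfg^1,\alpha^1(z)} .
$$
Refine the partition by the affine inequalities of Lemma \ref{L:two}, applied to $(\alpha^0(z),\alpha^1(z))$. On each part $W$ there are now a single constant basis $\bfh$ and definable functions $\alpha,\beta$ with
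\begin{equation}\label{E:ends}
|\cdot|_{z,0}\approx\|\cdot\|_{\bfh,\alpha(z)},\qquad
|\cdot|_{z,1}\approx\|\cdot\|_{\bfh,\beta(z)} .
\end{equation}
Refining again and permuting $\bfh$, we may assume that $\beta-\alpha$ is dominant on $W$.

Apply Lemma \ref{L:between} to \eqref{E:arc} and \eqref{E:ends}, with $p=p(z,t)$ and $q=p(z,1)-p(z,t)$. The value of $\rho$ is the same in all these estimates, and we get
$$
|\cdot|_{z,t}\approx\|\cdot\|_{\bfh,\ \alpha(z)+p(z,t)},\qquad z\in W,\quad 0\le t\le1 .
$$
This is \eqref{E:main} on $\Gamma(W\times(0,1))$, with the flat frame $\bfh$.

The new sets and exponents are obtained from objects of bounded complexity by fixed formulas, which involve boundedly many real constants. So they have bounded complexity. A final cell decomposition completes the induction and proves Theorem \ref{T:main}. \qed

\section{Complexes of chains}

In this section we omit $s$ from the notation and give $L^*$ the dual norms.

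\subsection{Definable chains}\label{SS:chains}
A \emph{$k$-chain} is a finite sum $z=\sum\tau_j\otimes v_j$, where $\tau_j\subset X$ is an oriented definable cell of dimension $k$ and $v_j$ is a section of $L^*$ over $\tau_j$. Chains are taken modulo linearity, change of orientation and subdivision. Supports are closed in $X$ and need not be compact.

These are the definable Borel--Moore chains; cf.\ \cite[\S9.2]{KS} and \cite[\S10]{SV}. They have a boundary $\partial$, computed in any triangulation, and restrictions $z\cut Q$ to definable sets $Q$. Chains with constant coefficients can also be multiplied by an interval, and pushed forward by continuous definable maps that are proper on the support.

The complexity of a chain refers to the cells $\tau_j$ and their number, and not to the coefficients. Writing $z$ with disjoint cells, put
$$
\|z\|_N=\max_j\ \sup_{\tau_j}\ \rho^N|v_j| .
$$
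For a closed definable set $Y\subset X$, let $\calC^N(Y)$ be the complex of chains supported in $Y$ along which $\rho^N|v_j|\to0$ as $\rho\to\infty$. It is normed by $\|\cdot\|_N$. Put $\calC^N=\calC^N(X)$.

We also need a scalar version. For a continuous definable function $\psi:Y\to\RR$, let $\calC(Y,\psi)$ be the complex of chains $z$ in $Y$, with coefficients in $\CC$, such that $\supp z\cap\{\psi\ge c\}$ is compact for every $c$. Its norm is the supremum of $e^\psi$ times the modulus of the coefficient. The sets $Y$ and the functions $\psi$ will always have bounded complexity.

\subsection{Controlled maps}
A linear map $f$ between such spaces is \emph{controlled} if, on every collection of chains of bounded complexity, the chains $fz$ have bounded complexity and $\|fz\|\le C\|z\|$. The bounds must be independent of $s$ and $N$.

The boundary is controlled, and so is restriction to a set of bounded complexity. A homotopy of bounded complexity that does not increase $\psi$ by more than a constant gives a controlled chain homotopy on $\calC(Y,\psi)$. In each case the reason is that the number of cells that meet at a point of the image is bounded by o-minimality.

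The controlled maps of bounded rank form an ideal. Let $\mathfrak A$ be the additive category of controlled maps modulo this ideal. We call $Y$ \emph{good} if there is a bounded $N_1$ such that the inclusions $\calC^{N+N_1}(Y)\to\calC^N(Y)$ are null-homotopic in $\mathfrak A$. We call $(Y,\psi)$ \emph{good} if $\calC(Y,\psi)$ is contractible in $\mathfrak A$.

\begin{Lem}\label{L:MV}
If the closed sets $Y'$, $Y''$ and $Y'\cap Y''$ are good, then so is $Y'\cup Y''$. The same holds for pairs with a common function $\psi$.
\end{Lem}

\begin{proof}
The sequence
$$
0\to\calC^N(Y'\cap Y'')\to\calC^N(Y')\oplus\calC^N(Y'')\to\calC^N(Y'\cup Y'')\to0
$$
is split in each degree by restricting a chain to $Y'$ and to $Y''\setminus Y'$. The splitting is controlled and does not depend on $N$. So we get exact triangles $F_N\to F'_N\to F''_N\to F_N[1]$ in the homotopy category of $\mathfrak A$, and the inclusions give morphisms between these triangles.

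Choose $N_1$ that works for the three given sets. Since $F_{N+2N_1}\to F_{N+N_1}$ is zero, the map $F''_{N+2N_1}\to F''_{N+N_1}$ lifts to $F'_{N+N_1}$. Hence $F''_{N+2N_1}\to F''_N$ factors through $F'_{N+N_1}\to F'_N$, which is zero. For pairs, use identity maps in place of the inclusions.
\end{proof}

\begin{Lem}\label{L:scalar}
Every pair $(Y,\psi)$ is good.
\end{Lem}

\begin{proof}
Suppose first that the values of $\psi$ lie in an interval of bounded length. Then all chains have compact support, and $e^\psi$ is constant up to a bounded factor. Triangulate $Y$. The closure in $Y$ of an open simplex is star-shaped in the coordinates of the simplex. The cone over the barycenter is a controlled homotopy between the identity and a map of rank one, so this closure is good. Lemma \ref{L:MV} and induction on the number of simplices show that $Y$ is good.

In general, Hardt's theorem gives boundedly many values $c_j$, at least one, outside which $\psi$ is a trivial fibration. Cover $\RR$ by the components of $\bigcup[c_j-1,c_j+1]$ and by the closures of the complementary intervals. The preimages of the former are good by the first case, and so are all level sets. By Lemma \ref{L:MV}, it remains to treat the preimage of a closed interval $I$ over which $\psi$ is trivial.

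Suppose $I$ has a left endpoint $a$. The trivialization retracts $\psi^{-1}(I)$ onto $\psi^{-1}(a)$ without increasing $\psi$, and chains in $\psi^{-1}(I)$ have compact support. So the identity is homotopic to a map that factors through the good set $\psi^{-1}(a)$.

Suppose $I=(-\infty,b]$. The trivialization gives a map $\eta:[0,\infty)\times\psi^{-1}(I)\to\psi^{-1}(I)$ with $\eta(0,y)=y$ and $\psi(\eta(t,y))=\psi(y)-t$. For a chain $z$, the part of $[0,\infty)\times\supp z$ on which $\psi\circ\eta\ge c$ is compact. So $z\mapsto-\eta_*([0,\infty)\times z)$ is defined, and it is a controlled contraction.
\end{proof}

\begin{Prop}\label{P:param}
There are $m$ and $N_1$ such that, for all $s$ and $N$, the inclusion $\calC^{N+N_1}\to\calC^N$ equals
$$
\partial k+k\partial+P,
$$
where $k$ and $P$ are controlled and $P$ is a chain map of rank at most $m$.
\end{Prop}

\begin{proof}
We must show that $X$ is good. Triangulate $X$ compatibly with the cells of Theorem \ref{T:main}. Let $\sigma$ be an open simplex and $\bar\sigma$ its closure in $X$. By Lemma \ref{L:MV} and induction on the number of closed simplices, it is enough to show that every closed $Y\subset\bar\sigma$ is good.

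The flat frame on $\sigma$ extends to the contractible set $\bar\sigma$. Let $f_i^*$ be the dual frame, and put $\ell_i=\log|f_i^*|$. By \eqref{E:main} and continuity,
$$
\Big|\sum c_if_i^*\Big|\approx\max_i|c_i|e^{\ell_i}\qquad\text{on }\bar\sigma .
$$
Let $\chi_i(x)$ be the lower limit of $-\varphi_i$ at $x\in\bar\sigma$, taken along $\sigma$. This function is definable, and $|\chi_i-\ell_i|\le\eps$, where $\eps$ is a bounded multiple of $\log\rho$.

We replace $\chi_i$ by a continuous function. Partition $\bar\sigma$ into cells on which $\chi_i$ is continuous, and extend $\chi_i$ from each cell to a continuous definable function on a neighborhood of the cell. Shrink this neighborhood to the interior of the set where the extension differs from $\chi_i$ by less than $3\eps$. It still contains the cell, because $\ell_i$ is continuous. A definable partition of unity now gives a continuous definable $\psi_i$ with $|\psi_i-\ell_i|\le4\eps$.

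Decompose chains along the frame $f_i^*$. For some bounded $N_0$, the inclusion $\calC^{N+2N_0}(Y)\to\calC^N(Y)$ then factors, by controlled chain maps, through
$$
\bigoplus_i\calC\big(Y,\ \psi_i+(N+N_0)\log\rho\big).
$$
These functions have bounded complexity, since $N$ enters only as a real parameter. Lemma \ref{L:scalar} completes the proof.
\end{proof}

\section{Proof of Theorems \ref{T:coh} and \ref{T:spec}}

\subsection{The \v Cech complex}
Since $1/\rho$ is 1-Lipschitz, Whitney's construction writes $X$ as a disjoint union of half-open dyadic cubes $Q$ whose diameters are comparable to $1/\rho$ and at most $1/(100\rho)$ on $Q$. Let $U_Q$ be the concentric open cube with sides $5/4$ times as long.

The cover $\{U_Q\}$ has bounded multiplicity. Its nonempty finite intersections $U_I$ are boxes with all sides comparable to $1/\rho$. On $U_I$, both $\rho$ and the norm of any flat section are constant up to a bounded factor. Let $\rho_I$ be the value of $\rho$ at the center. Since $|x|\le\rho$, a volume count gives
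\begin{equation}\label{E:sum}
\sum_Q\rho_Q^{-2n-1}\le C .
\end{equation}

Let $\check C$ be the complex of alternating \v Cech cochains $y_I\in L(U_I)$ such that $\sup\rho_I^{-N}|y_I|<\infty$ for some $N$. We compare it with three complexes $\calF$:
\begin{enumerate}
\item[(i)] the complex $\sw^\bullet(X;E)$;
\item[(ii)] the complex of $E$-valued forms such that, for some $N$,
$$
\sup_Q\ \rho_Q^{-N}\big(\|\omega\|_{L^2(U_Q)}+\|\nabla\omega\|_{L^2(U_Q)}\big)<\infty ;
$$
\item[(iii)] the complex $\calA^c=\bigcup_N\calA^c_N$. Here $\calA^c_N$ consists of the linear functionals $c$ on compactly supported chains such that $\sup|c(z)|/\|z\|_N$ is finite over every collection of chains of bounded complexity. These suprema are the seminorms of $\calA_N^c$.
\end{enumerate}

\begin{Lem}\label{L:cech}
Each of these complexes is homotopy equivalent to $\check C$. In cases {\rm(ii)} and {\rm(iii)}, the equivalences and the homotopies raise $N$ by a bounded amount and are bounded uniformly in $s$.
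\end{Lem}

\begin{proof}
Form the \v Cech double complex of families $\omega_I\in\calF(U_I)$ that satisfy the corresponding estimate with the same constants for all $I$. In case (iii), $\calF(U_I)$ is defined by chains with compact support in $U_I$. Augment the rows by $\calF$ and the columns by $\check C$.

The augmented rows are contracted by $(\kappa\omega)_I=\sum_Q\chi_Q\omega_{QI}$. In cases (i) and (ii), $\chi_Q$ is a smooth partition of unity whose derivatives of order $j$ are $O(\rho_Q^j)$. In case (iii), $\chi_Qc(z)=c(z\cut Q)$. The sums over all $Q$ are estimated by \eqref{E:sum}.

To contract the augmented columns, trivialize $E$ on $U_I$ by a flat frame that is orthonormal at the center. In case (iii), use the transpose of the cone over the center. In cases (i) and (ii), use the transpose of the usual homotopy operator for compactly supported forms on a box \cite[\S4]{BT}. That operator is built from bump functions and integration in one variable at a time. So its transpose is bounded on $L^2$, and bounded by powers of $\rho_I$ on currents of each finite order. In case (i) we also need the derivatives of the frame to be bounded by powers of $\rho$. This holds because the derivatives of $A$ are continuous and subanalytic, so that \L ojasiewicz's inequality applies to them.

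Let $D$ be the total differential of either augmented complex, and let $\kappa$ be the corresponding contraction of the rows or the columns. With the usual signs, $D\kappa+\kappa D=1+\nu$. Here $\nu$ commutes with $D$ and raises one of the two degrees, so it is nilpotent of bounded order. Hence $\kappa(1+\nu)^{-1}$ contracts the augmented complex. Thus both augmentations are homotopy equivalences, and all the maps involved are sums of boundedly many compositions of the operators above and the differentials.
\end{proof}

\subsection{Passing to noncompact chains}\label{SS:noncpt}
Define $\calA=\varinjlim\calA_N$ in the same way as $\calA^c$, but with functionals on $\calC^N$. The restriction $\calA_N\to\calA_N^c$ is injective. Indeed, the chains $z\cut\{\rho\ge R\}$ have bounded complexity and tend to zero in norm as $R\to\infty$. Conversely, any $c\in\calA^c_N$ extends to an element of $\calA_{N+1}$ by the formula
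$$
c(z)=\sum_j c\big(z\cut\{2^j\le\rho<2^{j+1}\}\big).
$$
Hence $\calA\simeq\calA^c$ as complexes, with bounds that are uniform in $s$.

\subsection{Proof of Theorem \ref{T:coh}}
Fix $s$. By Lemma \ref{L:cech} and Section \ref{SS:noncpt}, the tempered cohomology is the cohomology of $\calA$. We claim that the map from $\calA$ to the limit of the full algebraic duals, $\varinjlim(\calC^N)^*$, is a quasi-isomorphism.

Let $k$ and $P$ be as in Proposition \ref{P:param}. For \emph{any} functional $c$ on $\calC^N$, the functional $c\circ P$ lies in $\calA_{N+N_1}$, because $c$ is bounded on the finite-dimensional image of $P$. If $c$ is a cocycle, its restriction to $\calC^{N+N_1}$ is cohomologous to $c\circ P$. This proves surjectivity on cohomology. If $c\in\calA_N$ equals $b\circ\partial$ for some functional $b$, then on $\calC^{N+N_1}$ we have $c=(c\circ k+b\circ P)\circ\partial$. This proves injectivity.

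So the tempered cohomology is $\varinjlim H_\bullet(\calC^N)^*$. By Proposition \ref{P:param}, the maps $H_\bullet(\calC^{N+N_1})\to H_\bullet(\calC^N)$ have rank at most $m$. Therefore this limit has dimension at most $m$ and is dual to $\varprojlim H_\bullet(\calC^N)$. \qed

\subsection{Proof of Theorem \ref{T:spec}}
Let $X$ be a small tubular neighborhood of $M$, with the nearest point retraction $\pi$. Pull $E$ and $\nabla_s$ back to $X$, and take the weight
$$
\rho=\max\big(Ch(s),\ 1/\dist(x,\partial X)\big)
$$
with a large constant $C$.

Let $\mathcal D$ be the complex of $L^2$ forms $\omega$ on $M$ with $\nabla_s\omega\in L^2$, equipped with the graph norm. The pull-back $\pi^*$ maps $\mathcal D$ boundedly to the complex (ii). Let $\Theta$ be a Thom form with compact support in $X$, twisted by the orientation line of the normal bundle. Fiber integration against $\Theta$ is a chain map and a left inverse of $\pi^*$. On $\supp\Theta$ we have $\rho\le C'h(s)$, so its norm is at most a power of $h(s)$.

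Combine these maps with Lemma \ref{L:cech}, Section \ref{SS:noncpt} and the transpose of Proposition \ref{P:param}. We obtain operators $K$ and $\Pi$ on $\mathcal D$ with
$$
1=\nabla_sK+K\nabla_s+\Pi,\qquad \|K\|\le h(s)^{N},\qquad \operatorname{rank}\Pi\le m ,
$$
where $m$ and $N$ do not depend on $s$.

Put $\eps=h(s)^{-N-1}$, and let $W$ be the span of the coclosed eigenforms of $\Delta_s$ with eigenvalue at most $\eps^2$. If $\omega\in W$ and $\Pi\omega=0$, then, in $L^2$,
$$
\|\omega\|^2=\langle K\nabla_s\omega,\omega\rangle\le h(s)^N\eps\,\|\omega\|^2 .
$$
So $\omega=0$, and hence $\dim W\le m$. The exact eigenforms are the images of coclosed ones under $\nabla_s$, with the same eigenvalues. Therefore $\Delta_s$ has at most $2m$ eigenvalues in $[0,\eps^2]$. \qed

\subsection{The remote fiber}\label{SS:fiber}
Let $X=\RR^n$ and $\nabla=d-dp$, and take $\rho=C(1+|x|^2)^{l}$ with large $C$ and $l$. The local system $L^*$ is generated by a section of norm $e^{-p}$. So $\calC^N=\calC(\RR^n,-p_N)$, where $p_N=p-N\log\rho$. For $t\gg0$, the chains supported in $\{p_N\ge t\}$ form an acyclic subcomplex, by the proof of Lemma \ref{L:scalar}. Passing to the quotient gives
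$$
H_\bullet(\calC^N)=H_\bullet\big(\RR^n,\{p_N\ge t\}\big).
$$

We claim that $(1+|x|)\,|\operatorname{grad}p|\to\infty$ as $p\to+\infty$; compare the Appendix of \cite{BB}. Otherwise this quantity is bounded on some semialgebraic curve along which $p\to+\infty$. Integration along the curve then gives $p=O(\log|x|)$, which is impossible for an unbounded semialgebraic function.

Hence, for large $t$, the flow of $\operatorname{grad}p/|\operatorname{grad}p|^2$ identifies $\{p\ge t\}$ with $p^{-1}(t)\times[t,\infty)$, and $p_N$ increases along it at a rate of at least $1/2$. So $\{p_N\ge t\}$ is a deformation retract of $\{p\ge t\}$, and Theorem \ref{T:coh} gives
$$
H^{k+1}\big(\sw^\bullet(\RR^n),d-dp\big)\simeq H^{k+1}\big(\RR^n,\{p\ge t\}\big)\simeq\widetilde H^k\big(p^{-1}(t);\CC\big).
$$

\appendix
\section{Linear systems on an interval}

In this appendix we prove Proposition \ref{P:curve}. The ingredients are classical: a norm built from successive derivatives, as in the lattices of G\'erard and Levelt; block diagonalization, as in \cite{IS}; and a dichotomy argument of Levinson's type. What has to be checked is that they work uniformly in the parameters.

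All functions below are subanalytic in $(u,t)$, and a prime denotes $\partial/\partial t$. Constants $C,c>0$ depend only on the family.

\subsection{Bounds for derivatives}
We use the preparation theorem \cite{Par,LR}. It states that, on each cell of a finite partition, a subanalytic function has the form
$$
f=a(u)\,|t-\theta(u)|^{\nu}\,U,\qquad \nu\in\mathbb Q .
$$
Here $U$ is an analytic function, without zeros near a compact box, of finitely many expressions $b_j(u)|t-\theta(u)|^{\nu_j}$ that take values in this box. Hence $|f'|\le C|f|/|t-\theta|$.

Apply this to the entries of finitely many matrix functions $F$ and to their derivatives, up to a fixed order. We get a subanalytic family of finite sets $B=B_u\subset\RR$ outside which the functions $F$ are analytic and
\begin{equation}\label{E:der}
|F^{(j)}|\le Cw^j|F|,\qquad w=1/\dist(t,B).
\end{equation}
To \emph{enlarge $B$ for $F$} means to add points to $B$ so that \eqref{E:der} holds. This increases $w$, so earlier estimates of the form \eqref{E:der} remain true.

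The substitution $z=Gy$ takes the system $y'=Hy$ to $z'=H^Gz$, where $H^G=GHG^{-1}+G'G^{-1}$.

\begin{Lem}\label{L:diag}
For each $r$ there is $\kappa_r$ with the following property. Let $H$ be a subanalytic family of $r\times r$ matrix functions. Let $B_0$ be a subanalytic family of nonempty finite sets, and put $w_0=1/\dist(t,B_0)$. Then there are $B\supset B_0$ and an invertible matrix function $G$, analytic outside $B$, such that
$$
H^G=D+O(w),\qquad |G^{\pm1}|\le C\big(1+|H|/w_0\big)^{\kappa_r},
$$
where $D$ is diagonal.
\end{Lem}

\begin{proof}
We use induction on $r$, starting with $\kappa_1=0$. We may cut the interval into boundedly many parts, add the cut points to $B$, and treat the parts separately. Subtracting a scalar matrix, we may assume that $\tr H=0$.

{\it Step 1. Making the norm comparable to the spectral radius.} Enlarge $B_0$ for $H$, and call the resulting function $w_1$. Put $M=|H|+w_1$. The solutions of $y'=Hy$ satisfy $y^{(k)}=H_ky$, where $|H_k|\le CM^k$ for $k\le r$. For $\mu>0$ put
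$$
T_\mu v=\big(v,\ \mu^{-1}H_1v,\ \dots,\ \mu^{1-r}H_{r-1}v\big)\in\CC^{r^2}.
$$
Let $\mu=\mu(t)$ be the least number $\mu\ge w_1$ such that
\begin{equation}\label{E:mu}
|H_rv|\le\mu^r|T_\mu v|\qquad\text{for all }v .
\end{equation}
Then $\mu\le CM$. Write $T_\mu=UG_1$, where $U$ is an isometric embedding and $G_1$ is positive. We have
$$
|G_1^{-1}|\le1,\qquad |G_1|\le C(M/w_1)^{r-1}.
$$
Put $\widetilde H=H^{G_1}$, and enlarge $B$ for $\mu$, $U$, $\det G_1$ and $\widetilde H$.

For a solution $y$, the vector $Y=T_\mu y$ satisfies $|Y'|\le C(\mu+w)|Y|$ by \eqref{E:mu}. Since $z=G_1y=U^*Y$, we obtain
$$
|\widetilde H|\le C(\mu+w),\qquad \tr\widetilde H=(\log\det G_1)'=O(w).
$$
Let $K\ge1$ be a large constant. Where $\mu\le Kw$, the lemma holds with $D=0$. So assume that $\mu>Kw$.

By the minimality of $\mu$, equality holds in \eqref{E:mu} for some $v\ne0$. We have $y=U_0z$, where $U_0$ is the top block of $U$. Differentiating this $r$ times gives
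$$
y^{(r)}=U_0\widetilde H^rz+O(w\mu^{r-1})\,|z| .
$$
Take the solution that equals $v$ at the given point. There $|y^{(r)}|=\mu^r|z|$, so $|\widetilde H^r|\ge\mu^r/2$ if $K$ is large.

By the Cayley--Hamilton theorem, $|\widetilde H^r|$ is at most $C|\widetilde H|^{r-1}$ times the spectral radius. So the spectral radius is at least $c\mu$. The trace is $O(\mu/K)$. Hence, for large $K$, the spectrum of $\widetilde H$ splits into two nonempty parts at distance at least $c\mu$ from each other.

{\it Step 2. Separating the two parts.} From now on, each time we enlarge $B$, we discard the set where $\mu$ is at most a suitable constant times the new $w$. On that set the current matrix is $O(w)$, and the proof is complete.

The two spectral projections of $\widetilde H$ are bounded. Choose orthonormal bases of their images. This gives a bounded gauge transformation with bounded inverse, after which the matrix is $\Lambda+R$. Here $R=O(w)$, and $\Lambda=O(\mu)$ is block diagonal, with two blocks whose spectra are at distance at least $c\mu$.

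Write $R=R^d+R^o$ for the block diagonal and the off-diagonal parts. Suppose that $|R^o|\le Cw(w/\mu)^j$. On off-diagonal matrices, the operator $\Xi\mapsto[\Lambda,\Xi]$ has norm $O(\mu)$ and eigenvalues of modulus at least $c\mu$. So $[\Lambda,\Xi]=R^o$ has an off-diagonal solution with $|\Xi|\le C(w/\mu)^{j+1}$. We may assume that $|\Xi|\le1/2$. Enlarge $B$ for $\Xi$. Then
$$
(\Lambda+R)^{1+\Xi}=\Lambda+(R^d+\Xi R+\Xi')(1+\Xi)^{-1}=\Lambda+R^d+O\big(w|\Xi|\big).
$$
This raises $j$ by one. After $k$ repetitions the matrix is block diagonal, with blocks of size $O(\mu)$, up to an error $O(w(w/\mu)^k)$.

{\it Step 3. Induction.} Take $k\ge2\kappa_{r-1}$. Apply the induction hypothesis to the two blocks, with the current $B$ in the role of $B_0$. The resulting gauge transformation and its inverse are $O((\mu/w)^{\kappa_{r-1}})$, so the error of Step 2 remains $O(w)$. Finally, $\mu/w\le CM/w_1$ and $M/w_1\le1+|H|/w_0$. So we can take $\kappa_r=\kappa_{r-1}+r-1$.
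\end{proof}

\subsection{Proof of Proposition \ref{P:curve}}
Write $\rho(t)$ for $\rho(\gamma(t))$. Choose a piecewise analytic orthonormal frame of $\gamma^*E$, and choose $B_0$ so that \eqref{E:der} holds for this frame. Put the left endpoint of $J$ in $B_0$, so that $w_0\ge1/(2\rho)$. In this frame, flat sections solve a system whose matrix satisfies $|H|\le C(\rho+w_0)$. So Lemma \ref{L:diag} gives $G$ with $|G^{\pm1}|\lesssim1$. Enlarge $B$ for $G$.

The set $B$ has bounded cardinality, $\rho(t)$ is nondecreasing, and $|t|\le\rho(t)$. Hence, for $a<t$ in $J$,
\begin{equation}\label{E:int}
\int_a^t\min(w,\rho)\le C\log\rho(t).
\end{equation}
Cut $J$ so that on each open piece either $w\ge\rho$ or $w<\rho$.

In the first case $|y'|\le\sqrt n\min(w,\rho)\,|y|$. By \eqref{E:int}, we can take all $\lambda_i=0$ and any basis that is orthonormal at the left endpoint.

In the second case, let $z$ be the coordinate vector of $y$ after the gauge transformation $G$. Then
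$$
|z|\approx|y|,\qquad z'=Dz+O(w)|z|,\qquad |D|\lesssim1 .
$$
Put $\lambda_i=\operatorname{Re}D_{ii}$. Cut again and renumber, so that $\lambda_1\ge\dots\ge\lambda_r$ and each difference $\lambda_j-\lambda_{j+1}$ is either at least $Kw$ throughout the piece or less than $Kw$ throughout. Here $K$ is a large constant. The large differences divide the indices into consecutive groups $\Gamma$, and within a group the $\lambda_i$ differ by $O(w)$.

Let $\eps=1/(10r)$, and suppose that $\lambda_j-\lambda_{j+1}\ge Kw$. Split $z$ into the parts $z_{\le j}$ and $z_{>j}$. At a point where $|z_{>j}|/|z_{\le j}|$ equals $\eps$ or $1/\eps$, we have
$$
\frac{d}{dt}\log\frac{|z_{>j}|}{|z_{\le j}|}\le-Kw+\frac{Cw}{\eps}<0 .
$$
So the cone $|z_{>j}|\le\eps|z_{\le j}|$ is invariant forward in time, and the cone $|z_{\le j}|\le\eps|z_{>j}|$ is invariant backward in time.

Take the solutions with $z_{>j}=0$ at a point near the left end of the piece. Let this point tend to the end, and pass to a limit in the Grassmannian. We get a space $V^+_j$ of solutions, of dimension $j$, that stays in the first cone. In the same way, the right end gives a space $V_j^-$, of dimension $r-j$, that stays in the second cone. Let $V_r^+=V_0^-$ be the space of all solutions.

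For a group $\Gamma=\{i+1,\dots,j\}$, put $V_\Gamma=V^+_j\cap V^-_i$. Its dimension is at least $j-i$. Its elements satisfy $|z-z_\Gamma|\le2\eps|z|$, where $z_\Gamma$ is the part of $z$ with indices in $\Gamma$. By the choice of $\eps$, the space of solutions is therefore the direct sum of the $V_\Gamma$. Moreover, at every $t$, the norm of a solution is comparable to the largest norm of its components.

For nonzero $z\in V_\Gamma$ and $l\in\Gamma$ we have
$$
\frac{d}{dt}\log|z_\Gamma|=\lambda_l+O(w).
$$
By \eqref{E:int}, the corresponding flat section satisfies $|y(t)|\approx|y(a)|\exp\int_a^t\lambda_l$, where $a$ is the left endpoint of the piece. In each $V_\Gamma$, choose a basis that is orthonormal for the norm $|y(a)|$. The union of these bases is the required basis $\bff$. The estimate extends to the endpoints by continuity. \qed

\begin{thebibliography}{KNPS}

\bibitem[BE]{BE} S.~Bloch and H.~Esnault, \emph{Homology for irregular connections}, J. Th\'eor. Nombres Bordeaux \textbf{16} (2004).

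\bibitem[BT]{BT} R.~Bott and L.~Tu, \emph{Differential forms in algebraic topology}, Springer, 1982.

\bibitem[BB]{BB} A.~Braverman and M.~Braverman, \emph{Tempered currents and the cohomology of the remote fiber of a real polynomial map}, arXiv:alg-geom/9704001.

\bibitem[CLR]{CLR} G.~Comte, J.-M.~Lion and J.-P.~Rolin, \emph{Nature log-analytique du volume des sous-analytiques}, Illinois J. Math. \textbf{44} (2000).

\bibitem[DK]{DK} A.~D'Agnolo and M.~Kashiwara, \emph{Riemann--Hilbert correspondence for holonomic D-modules}, Publ. Math. IH\'ES \textbf{123} (2016).

\bibitem[D]{Dries} L.~van den Dries, \emph{Tame topology and o-minimal structures}, Cambridge Univ. Press, 1998.

\bibitem[DM]{DM} L.~van den Dries and C.~Miller, \emph{On the real exponential field with restricted analytic functions}, Israel J. Math. \textbf{85} (1994).

\bibitem[H]{Hien} M.~Hien, \emph{Periods for flat algebraic connections}, Invent. Math. \textbf{178} (2009).

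\bibitem[HT]{HT} H.~Hu and J.-B.~Teyssier, \emph{Cohomological boundedness for flat bundles on surfaces and applications}, arXiv:2204.14230.

\bibitem[IS]{IS} M.~Iwano and Y.~Sibuya, \emph{Reduction of the order of a linear ordinary differential equation containing a small parameter}, K\=odai Math. Sem. Rep. \textbf{15} (1963).

\bibitem[KLP]{KLP} M.~Kapovich, B.~Leeb and J.~Porti, \emph{A Morse lemma for quasigeodesics in symmetric spaces and euclidean buildings}, Geom. Topol. \textbf{22} (2018).

\bibitem[KS]{KS} M.~Kashiwara and P.~Schapira, \emph{Sheaves on manifolds}, Springer, 1990.

\bibitem[KNPS]{KNPS} L.~Katzarkov, A.~Noll, P.~Pandit and C.~Simpson, \emph{Harmonic maps to buildings and singular perturbation theory}, Comm. Math. Phys. \textbf{336} (2015).

\bibitem[Ke]{Ked} K.~Kedlaya, \emph{Good formal structures for flat meromorphic connections, II: excellent schemes}, J. Amer. Math. Soc. \textbf{24} (2011).

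\bibitem[Ku]{Kuw} T.~Kuwagaki, \emph{$\hbar$-Riemann--Hilbert correspondence}, arXiv:2202.04400.

\bibitem[LNV]{LNV} D.~Le Peutrec, F.~Nier and C.~Viterbo, \emph{Bar codes of persistent cohomology and Arrhenius law for $p$-forms}, arXiv:2002.06949.

\bibitem[LR]{LR} J.-M.~Lion and J.-P.~Rolin, \emph{Th\'eor\`eme de pr\'eparation pour les fonctions logarithmico-exponentielles}, Ann. Inst. Fourier \textbf{47} (1997).

\bibitem[Moc]{Moc} T.~Mochizuki, \emph{Wild harmonic bundles and wild pure twistor $D$-modules}, Ast\'erisque \textbf{340} (2011).

\bibitem[Mor]{Mor} G.~Morando, \emph{Preconstructibility of tempered solutions of holonomic $D$-modules}, arXiv:1007.4158.

\bibitem[P]{Par} A.~Parusi\'nski, \emph{Lipschitz stratification of subanalytic sets}, Ann. Sci. \'Ecole Norm. Sup. \textbf{27} (1994).

\bibitem[S]{Sab} C.~Sabbah, \emph{Introduction to Stokes structures}, Lecture Notes in Math. \textbf{2060}, Springer, 2013.

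\bibitem[SV]{SV} W.~Schmid and K.~Vilonen, \emph{Characteristic cycles of constructible sheaves}, Invent. Math. \textbf{124} (1996).

\end{thebibliography}

\end{document}
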